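# On the Fractional Stochastic Heat Equation with Spatially-Colored Forcing: A Bramson Correction and a Stable Limit Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the parabolic Anderson model $\partial_tu=-(-\Delta)^{\alpha/2}u+u\dot F$ on $\mathbb R^d$, where $0<\alpha<2$ and $\dot F$ is white in time and colored in space. We prove a limit theorem in every dimension, whenever the almost-sure Liapounov exponent $\lambda$ is negative. For constant initial data, $\log u_t(x)-\lambda t+\frac{3(d+\alpha)}{2d}\log t$ converges in law to the logarithm of a randomly scaled stable variable of index $d/(d+\alpha)$. We also find the limiting spatial distribution of the mass of the fundamental solution. It is described by the maximum of a Brownian excursion.

## 1. Introduction and Statements of Main Results

This paper determines the large-time behavior, in law, of the solution to
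$$\frac{\partial}{\partial t}u_t(x)=(\mathcal Lu_t)(x)+u_t(x)\dot F_t(x),\qquad t>0,\ x\in\mathbb R^d.\tag{1.1}$$
Here $\mathcal L=-(-\Delta)^{\alpha/2}$, with $0<\alpha<2$, generates a stable process $X$ with Lévy density $J(z)=c_J|z|^{-d-\alpha}$. The Gaussian noise has covariance $\delta_0(t-s)f(x-y)$, where $f=\phi*\phi(-\,\cdot)$ for a nonzero, nonnegative $\phi\in C_c^\infty(\mathbb R^d)$.

Foondun and Khoshnevisan [FK] studied the long-time behavior of such equations through the growth of moments of order at least two. Those moments are produced by rare peaks. We ask what the solution typically looks like.

Let $Z_t$ be the total mass of the solution started from $\delta_0$, and set
$$\gamma(p):=\lim_{t\to\infty}\frac{\log \mathrm EZ_t^p}{t}\quad(0<p\le1),\qquad \lambda:=\lim_{t\to\infty}\frac{\mathrm E\log Z_t}{t},\qquad p_*:=\frac d{d+\alpha}.$$

**Condition 1.1.** $\lambda<0$.

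This condition is called very strong disorder, and we assume it throughout. It holds for every $d$ and $\alpha$ when the noise is strong enough (Remark 2.3).

**Theorem 1.2.** *There are a constant $\varsigma\in(0,\infty)$ and a random variable $\Xi\in(0,\infty)$ with the following property. Let $u_0=\delta_0$, and let $\mathcal M_t$ be the image of the measure $t^{3/(2p_*)}e^{-\lambda t}u_t(x)\,dx$ under $x\mapsto\log^+|x|/(\varsigma\sqrt t)$. Then, as random finite measures,*
$$\mathcal M_t\ \Longrightarrow\ \Xi\sum_{i\ge1}\Gamma_i^{-1/p_*}\delta_{\mathfrak m_i}\qquad(t\to\infty).$$
*Here $\{\Gamma_i\}$ is a unit-rate Poisson process, each $\mathfrak m_i$ is the maximum of a standard Brownian excursion, and $\Xi,\{\Gamma_i\},\mathfrak m_1,\mathfrak m_2,\dots$ are independent.*

By time reversal, $Z_t$ has the law of the solution at $(t,x)$ with $u_0\equiv1$. This gives the following.

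**Corollary 1.3.** *If $u_0\equiv1$, then for every $x$,*
$$\log u_t(x)-\lambda t+\frac{3(d+\alpha)}{2d}\log t\ \Longrightarrow\ \log\Xi+\log\mathcal S,$$
*where $\mathcal S$ is a positive $p_*$-stable variable independent of $\Xi$.*

The constant $\varsigma$ can be read from the Liapounov exponents.

**Theorem 1.4.** *We have $\gamma(p)=\lambda p$ for $0<p\le p_*$, and*
$$\gamma(p)-\lambda p\sim\tfrac18\varsigma^2(d+\alpha)^2(p-p_*)^2\qquad(p\downarrow p_*).$$

**Remark 1.5.** The massive operators $\mathcal L+b$ of [FK] multiply the solution by $e^{bt}$. At the critical mass $b=-\lambda$, the solution therefore decays at the exact rate $t^{-3(d+\alpha)/(2d)}$.

Let us put these results in context. For the Laplacian on the line with white noise, $\log u_t$ has Tracy–Widom fluctuations of order $t^{1/3}$ [ACQ]. Corollary 1.3 shows that a stable generator behaves quite differently, however close $\alpha$ is to $2$. Work on polymers with stable jumps has established disorder transitions and localization [Co, We, Ba]. Wei [We] also showed, for certain one-dimensional models, that the polymer travels farther than $t^{1/\alpha}$.

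A correction $-\frac32\log t$ and a stable limit are known for polymers on trees [Br, DS, HS, Ma], where the proofs use exact branching. Equation (1.1) has no such structure. We know of no earlier limit theorem for it under Condition 1.1.

The proof removes the jumps larger than $e^k$ and follows the tail exponent $p$ of $\sup_te^{-at}Z_t$ as $k$ grows. The quantity $\nu=\frac d2(1-p_*/p)$ turns out to solve the Riccati equation $d\nu/dk=I(a)-\nu^2$, up to summable errors. This is the flow that Derrida and Retaux [DR] found in a toy model of depinning; see also [HMP]. Other borrowed ideas are as follows:

- Our renewal theorem is in the tradition of Kesten [Ke] and Goldie [Go].
- The use of localization at record times follows Junk and Lacoin [JL].
- Lemma 3.6 is a weak Harris argument in the sense of [HMS].

Section 2 introduces the truncated equations. Section 3 proves the renewal theorem, and Section 4 contains a priori estimates. Section 5 derives the flow and proves Theorem 1.4. Section 6 proves a local limit theorem, and Section 7 proves Theorem 1.2.

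We end with notation. The symbol $\square$ denotes a unit lattice cube, $\|u\|$ is the mass of a measure $u$, and $N_q(u):=\sum_\square u(\square)^q$. For space-time measures, $N_q$ sums over unit space-time cells. We write $\Lambda_\ell:=[0,\ell)^d$. Exponents range over compact subsets of $(0,1)$. The constants $c,C$ never depend on the truncation level or on the initial data.

## 2. The Equation with Truncated Jumps

### 2.1. Preliminaries

Fix a *level* $k\ge1$, put $R:=e^k$, and fix a *discount* $a$ in a bounded set. A *source* is a measure $S$ on $\mathbb R_+\times\mathbb R^d$, and an initial measure is a source at time $0$. Define
$$u^S_t(A):=\int_{s\le t}S(ds\,dx)\,e^{-a(t-s)}\,\mathbf E_{s,x}\Big[e^{\int_s^tF(dr,X_r)-f(0)(t-s)/2};\ X_t\in A,\ \text{no jump exceeds }R\Big].$$
For $k=\infty$ and $a=0$ this is the Feynman–Kac formula for (1.1). Sources have bounded time support and satisfy $N_q(S)<\infty$ for all $q>0$. Upper bounds extend to other sources by monotone convergence.

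Put $m^S(t):=\|u^S_t\|$. The *state* $S_t$ is the source made of $u^S_t$ and the unborn part of $S$, shifted back by $t$. It is a strong Markov process. A *part* of $u^S$ is obtained by restricting the set of paths. Parts confined to regions that are farther apart than the range of $f$ are independent.

Let $P_t$ denote convolution with the law of $X_t$ on the event that no jump exceeds $R$. We write $P_t=P_t^\flat P_t^\sharp$, where $P^\flat$ contains the jumps of size at most one.

We use three standard facts.

1. A sum $Y$ of weights of paths of duration at most $t$ satisfies $\mathrm EY^2\le e^{f(0)t}(\mathrm EY)^2$. Hence
$$e^{-f(0)t}(\mathrm EY)^q\le \mathrm EY^q\le(\mathrm EY)^q\qquad(0<q<1).\tag{2.1}$$

2. By the exponential Chebyshev inequality, the paths that move farther than $\ell$ within time $t$ have mean weight at most
$$Ce^{Ct-\ell/(CR)}.\tag{2.2}$$

3. *Kahane's inequality* [Ka]. Consider a function of mean-one Gaussian exponentials whose second partial derivatives are all nonpositive. Its expectation does not decrease when the covariances decrease pointwise. Since $f\ge0$, this applies when different portions of the paths are driven by independent copies of $F$.

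Let $\mathcal C_q$ be the class of translation-invariant functionals $H(u)=\int\langle u,w\rangle^q\,\pi(dw)$, where $\pi$ is a measure on nonnegative functions. Such an $H$ is monotone, concave and subadditive, and $H^{1/q}$ is superadditive. Concavity and (2.1) give, for measures $\rho$ and parts $v$ of bounded duration,
$$H(\rho*u)\ge\|\rho\|^qH(u),\qquad cH(\mathrm Ev)\le \mathrm EH(v)\le H(\mathrm Ev).\tag{2.3}$$

**Lemma 2.1.** *Let $H\in\mathcal C_q$ be bounded by a multiple of $N_q$, and put $H_t(u_0):=\mathrm EH(u_t)$. Then $H_{t+1}\le CH_{t+2}(\delta_0)N_q$.*

*Proof.* Since $H_t\in\mathcal C_q$, we may take $t=0$. Let $b$ be the supremum of $H_1(\rho)$ over probability measures $\rho$ on a unit cube, so that $H_1\le bN_q$. By (2.3),
$$H_1(\rho)\le CH(P_1\rho)\le CH(P_1P_1^\flat\rho)\le CH_1(P_1^\flat\rho).$$
The kernel of $P_1^\flat$ is bounded, continuous and positive, and has exponential tails. So for each $\epsilon>0$ we have $P_1^\flat\rho\le C_\epsilon P_1\delta_0+\rho'$ with $N_q(\rho')\le\epsilon$. Thus $b\le C_\epsilon H_2(\delta_0)+C\epsilon b$. Take $\epsilon$ small. ∎

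Take $a=0$ and $u_0=\delta_0$ for a moment. By (2.3), $\mathrm E\|u_t\|^q$ is supermultiplicative. Its growth rate $\gamma_k(q)$ therefore exists and equals $\sup_tt^{-1}\log \mathrm E\|u_t\|^q$. It is convex in $q$ and increases to $\gamma(q)$ as $k\to\infty$. Put $a_k(q):=\gamma_k(q)/q$, which is nondecreasing in $q$. Gaussian concentration gives
$$0\le q^{-1}\log \mathrm EZ_t^q-\mathrm E\log Z_t\le qf(0)t/2,$$
so $\lambda=\lim_{q\downarrow0}\gamma(q)/q$.

Lemma 2.1, (2.2) and Hölder's inequality show that a unit source on $[0,1)\times\square$ satisfies
$$\mathrm EN_q(u_t)\le C(Rt)^{2d}e^{q(a_k(q)-a)t}\qquad(t\ge1).\tag{2.4}$$
So, with $a=0$, $\gamma_k(q)$ also equals $\inf_tt^{-1}\log\sup_{u_0}\mathrm EN_q(u_t)/N_q(u_0)$. Being both a supremum and an infimum of continuous functions of $k$, it is continuous in $k$.

### 2.2. An invariant functional

A *system* is a pair $(k,p)$, with the discount $a=a_k(p)$.

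**Proposition 2.2.** *Every system has a functional $\Phi$ on sources that is $p$-homogeneous, monotone, concave, subadditive and invariant under space-time shifts. On initial measures it satisfies (2.3), and*
$$\Phi(\delta_0)=1,\qquad\|u\|^p\le\Phi(u)\le CN_p(u).$$
*The process $M_t:=\Phi(S_t)$ is a continuous martingale, and*
$$d\langle M\rangle_t\le C\min\{M_t^2,\,N_{2p}(u_t)\}\,dt.\tag{2.5}$$
*Moreover, $a_k(p)$ is strictly increasing in $k$.*

*Proof.* Take $H(u)=\int u(z+\square)^p\,dz\asymp N_p(u)$. The quantity $\sup_uH_t(u)/H(u)$ is submultiplicative, with growth rate zero by (2.4). It is therefore at least one, and Lemma 2.1 gives $H_t(\delta_0)\ge c$. Consider
$$\Phi^{(\epsilon)}:=\int_0^\infty e^{-\epsilon t}H_t\,dt\Big/\int_0^\infty e^{-\epsilon t}H_t(\delta_0)\,dt .$$
The denominator diverges as $\epsilon\to0$, and $\Phi^{(\epsilon)}\le CN_p$ for small $\epsilon$. By subadditivity and separability, a subsequence converges on all absolutely continuous measures. The limit satisfies $\mathrm E\Phi(u_t)=\Phi(u_0)$. Extend it by setting $\Phi(S):=\mathrm E\Phi(u_t^S)$ for large $t$.

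The Clark–Ocone integrand of $\Phi^{(\epsilon)}(u_t)$ at time $s$ is a positive measure. Its mass is at most $p\,\mathrm E[\Phi^{(\epsilon)}(u_t)|\mathcal F_s]$. Its mass in $\square$ is at most $Cu_s(\square)^p$, because $yx^{p-1}\le y^p$ for $y\le x$. Since $f$ has compact support, this gives (2.5), and the bound passes to the $L^2$ limit.

Finally, let $k'>k$, and let $J'$ be $J$ restricted to $R<|z|\le e^{k'}$. The level-$k'$ solution is $u_1+v_1$, with $\mathrm Ev_1\ge cJ'*P_1u_0$. The reverse Minkowski inequality and (2.3) give
$$(\mathrm E\Phi(u_1+v_1))^{1/p}\ge(1+c\|J'\|)\Phi(u_0)^{1/p}.$$
Hence $a_{k'}(p)>a$. ∎

**Remark 2.3.** For $q\in(p_*,1)$ we have $\gamma(q)\le\log\sup_\rho \mathrm EN_q(u_1^\rho)$, with $\rho$ as in Lemma 2.1. The series defining $\mathrm EN_q$ is dominated uniformly in $f$. Cover most paths by finitely many sets, on each of which $\int_0^1f(X_s-X_s')\,ds\ge f(0)/2$. Kahane's inequality then shows that each term tends to zero when $f$ is multiplied by a large constant. So Condition 1.1 holds for strong noise.

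## 3. A Renewal Theorem

### 3.1. Tail estimates

Let $p_\circ:=\inf\{p:\gamma(p)>\lambda p\}$. Since $\gamma(1)=0$, Condition 1.1 gives $p_\circ<1$.

**Lemma 3.1.** *Let $r\in(p_\circ,1)$. There are $k_0$, $\epsilon_0>0$ and $t_0\in\mathbb N$ such that every system with $k\ge k_0$ and $a\le\lambda+\epsilon_0$ satisfies*
$$\mathrm EN_r(u_{t_0})\ge2N_r(u_0),\qquad N_r(u)^{1/r}\le C\Phi(u)^{1/p}.\tag{3.1}$$

*Proof.* Choose $\epsilon_0$ and a level with $a_k(r)>\lambda+\epsilon_0$, and use the discount $\lambda+\epsilon_0$. By (2.2), $\max_\square \mathrm Eu_t^{\delta_0}(\square)^r$ grows exponentially. By reflection symmetry and concavity, so does $\mathrm Eu_{2t}^{\delta_0}([-1,1]^d)^r$. After one more unit of time, the same holds for each cube of side $1/2$ with a corner at the origin.

Monotone convergence and concavity now give $t_0$ and $\ell$ with the following property. Start from any probability measure on $\square$. Let $Y$ be the mass in $\square$ at time $t_0$ of the paths that stay within distance $\ell$. Then $\mathrm E(Y\wedge\ell)^r\ge2$. This proves the first inequality.

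Iterate this step and discard the excess mass. If $Y_n$ is the mass retained after $n$ steps, then $2^{-n}Y_n^r$ is a submartingale. So a mass $y\le x$ reaches $x$ with probability at least $(y/\ell x)^r$. Well-separated cubes behave independently. Hence $\sup_t\|u_t\|\ge N_r(u_0)^{1/r}$ with probability at least $c$. Doob's inequality for $M$ gives the second inequality. ∎

Apply (3.1) with $u=P_1\delta_0$ and a fixed small $p$, and let $k\to\infty$. We get $\int_{|z|>1}J^r<\infty$. Therefore $p_\circ\ge p_*$.

From now on $r$ is slightly larger than $p_\circ$, and constants may depend on $r$. All systems have $k$ large and $p$ close to $p_\circ$, so that (3.1) holds and $p+c\le r\le2p-c$. Define
$$\sigma_x:=\inf\{t:M_t\ge x\},\qquad\bar u_n:=u_n+\int_n^{n+1}u_s\,ds,\qquad\Sigma(\tau):=\sum_{n\le\tau}N_r(\bar u_n).$$

**Lemma 3.2.** *For $x\ge M_0$,*
$$\mathrm E\Sigma(\sigma_x)\le Cx^{r/p-1}M_0,\qquad \mathrm P\{\Sigma(\infty)^{p/r}>x\}\le CM_0/x.$$

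*Proof.* By (2.1), $\mathrm E[N_r(\bar u_n)|\mathcal F_n]\le C\mathrm E[N_r(u_{n+2})|\mathcal F_n]$. By (3.1),
$$N_r(u_n)\le \mathrm E[N_r(u_{n+t_0})-N_r(u_n)\,|\,\mathcal F_n].$$
Sum along each residue class modulo $t_0$. This bounds $\mathrm E\Sigma(\sigma_x)$ by $C\sup \mathrm EM_\tau^{r/p}$, taken over bounded stopping times $\tau\le\sigma_x+2+t_0$. By (2.5), this is at most $Cx^{r/p-1}M_0$. The second bound follows from the first and Doob's inequality. ∎

**Lemma 3.3.** *If $p<p'$ and $\Phi$ belongs to $(k,p)$, then*
$$a_k(p')-a_k(p)\ge c\,[(p'-p)R^{-d}\Phi(1_{\Lambda_R})]^2.$$

*Proof.* Let $w$ be the solution started from $1_\square$, and let $\Lambda$ run over a grid of cubes of side $R$. Invariance of $\Phi$ and time reversal give, for every $n$,
$$R^{-d}\Phi(1_{\Lambda_R})\le C\,\mathrm E\sum_\Lambda w_n(\Lambda)^p.$$
Sum over $n\le t$, where $1\le t\le1/(a_k(p')-a_k(p))$. By (2.2), all but $Ct^{d+1}$ of the terms have a bounded total. Up to time $t$, $w$ is at most $e$ times the solution of the system $(k,p')$. Hölder's inequality and Lemma 3.2 for that system bound the sum by
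$$\frac{Ct^{(d+1)(1-p/r)}}{p'-p}\le\frac{C\sqrt t}{p'-p}.$$
The lemma follows. ∎

In particular, the *relaxation time*
$$T:=1/(a-a_k(p_*/4))$$
is finite, and $M_\infty=0$ by (2.4). For functions $m\ge0$ on $\mathbb R$, put
$$|m|:=\Big(\int\Big(\int_s^{s+1}m\Big)^rds\Big)^{1/r}.$$
Note that $\int m^r\le|m|^r$ and $|m^S|^r\le C\Sigma(\infty)$.

**Lemma 3.4.** *Let $M_0=1$. With probability at least $1/2$, some closed unit cube carries mass at least $c$ before $M$ leaves $(1/2,2)$. Consequently, for every source and every $x\ge\Phi(S)$,*
$$\mathrm P\Big\{\sup_s\int_s^{s+1/2}(m^S)^p>cx\Big\}\ge c\,\Phi(S)/x.\tag{3.2}$$

*Proof.* Stop when $M$ leaves $(1/2,2)$ or some cube has mass $\epsilon$. By (2.5) and Lemma 3.2, the stopped martingale has variance at most $C\epsilon^{2p-r}$. This proves the first claim. For (3.2), apply it at time $\sigma_x$, which is finite with probability $\Phi(S)/x$. Then use the Paley–Zygmund inequality. ∎

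Thus, for $0<\eta\le1/2$,
$$\mathrm E|m^S|^{p(1-\eta)}\asymp\eta^{-1}\Phi(S)^{1-\eta}.\tag{3.3}$$
It follows that if a primed system has $k'\ge k$ and $a'\le a$, then
$$\Phi'^{\,1/p'}\ge c\,\Phi^{1/p}.\tag{3.4}$$

### 3.2. Regeneration

If $M$ is bounded up to a stopping time $\tau$, define a probability on $\mathcal F_\tau$ by
$$\hat{\mathrm P}(E):=\mathrm E[M_\tau;\,E,\ \tau<\infty]/M_0.$$
These probabilities are consistent, and the state is Markov under them. A subscript $\xi$ denotes translation by $\xi$.

**Lemma 3.5.** *For each $\theta>0$ there are $B$ and $s$, independent of the system, with the following property. Let $\psi$ be the multiple of $P_s\delta_0$ with $\Phi(\psi)=1$. For every source $S=S^1+S^2+S^3$, there is a finite stopping time $\tau$ such that $M/M_0\in[1/B,B]$ on $[0,\tau]$ and, with $\hat{\mathrm P}$-probability at least $1-\theta$,*
$$\Phi(|S^i_\tau-\mu_i\psi_\xi|)\le\theta M_\tau\quad(i=1,2,3)\quad\text{for some $\xi$ and some $\mu_i\ge0$}.\tag{3.5}$$

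*Proof.* It suffices to achieve (3.5) with probability $c(\theta)>0$, since the attempt can be repeated. By Lemma 3.4 we may assume that $M_0=1$ and $u_0(\square)\ge c$.

We choose parameters $s,\rho,\mathsf h,s'$, in this order. Take $\rho'<\rho/2$ such that
$$f_1:=\inf_{|x|\le2\rho'}f\ >\ f_2:=\sup_{|x|\ge\rho}f,$$
and take $\xi$ with $u_0(B(\xi,\rho'))\ge c\rho'^{\,d}$. Shift the noise by the Cameron–Martin function $(\mathsf h/s')1_{[0,s']}(t)f(x-\xi)$. Under the shifted law, split the state at time $s'+s$ into three parts.

*Paths that avoid $B(\xi,\rho)$ during $[0,s']$, together with the unborn source.* Their expected $\Phi$ is at most $e^{p\mathsf hf_2}$.

*Paths that visit this ball and oscillate by more than $\rho$ during $[0,s']$.* Their expected $\Phi$ tends to zero with $s'$, uniformly in $k$. For paths with no jump larger than one, this follows from $\Phi\le CN_p$. The other paths have mean measure at most $Ce^{\mathsf hf(0)}s'P_1^\sharp \mathrm Eu_{s'}$ at time $s'$, and (2.3) applies.

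*The remaining paths.* At time $s'$, their mean measure is carried by $B(\xi,2\rho)$ and has mass $\mu\ge c\rho'^{\,d}e^{\mathsf hf_1}$. At time $s'+s$, their density has relative variance $O(s)$. So the $\Phi$-distance of this part from $\mu e^{-as}P_s\delta_\xi$ has expectation at most
$$C\mu^p\big[s^{p/2}+N_p(|P_s^\flat(\pi-\delta_\xi)|)\big],$$
where $\pi$ is a probability measure on $B(\xi,2\rho)$. The bracket is small when $s$, and then $\rho$, are small.

Take $\mathsf h$ large and then $s'$ small. The same bounds apply to each $S^i$. So (3.5) holds, with $M_{s'+s}\ge1$, with shifted probability at least $1/2$. Its original probability is then at least $c(\theta)$. The probability that $M$ exceeds $B$, or falls below $1/B$ and returns to $1$, is at most $2/B$. Choose $B$ large. ∎

Put $D(S,S'):=\inf_{b>0}(\Phi(|bS'-S|)/\Phi(S))^{1/2}$.

**Lemma 3.6.** *There is a constant $B$ with the following property. Let $A$ be a function of nonzero sources that is invariant under scaling and spatial translation. Suppose that $|A|\le1$, that $|A(S)-A(S')|\le D(S,S')$, and that $|A(S)-\hat{\mathrm E}A(S_\tau)|\le\epsilon$ whenever $\tau\le\sigma_{B\Phi(S)}$. Then the oscillation $\omega$ of $A$ is at most $C\sqrt\epsilon$.*

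*Proof.* Let $\Phi(S)=1$ and $S'=S+D^{2/p}\zeta$, where $\Phi(|\zeta|)=1$ and $D^2\le\theta$. Apply Lemma 3.5 to $S+\zeta^++\zeta^-$, and call its martingale $\mathbf M$. Write $D_\tau:=D(S_\tau,S'_\tau)$. Taking $b=1$ always gives $M_\tau D_\tau\le D(M_\tau\mathbf M_\tau)^{1/2}$.

Suppose that (3.5) holds and $M_\tau\ge\sqrt\theta\,\mathbf M_\tau$. Write $S_\tau=\mu_0\psi_\xi+e_0$ and $\zeta_\tau=\mu_1\psi_\xi+e_1$. With $b=(1+D^{2/p}\mu_1/\mu_0)^{-1}$,
$$bS'_\tau-S_\tau=(b-1)e_0+bD^{2/p}e_1 .$$
The absolute value of this measure has $\Phi$ at most $CD^2\sqrt\theta\,\mathbf M_\tau$. Combining the cases gives $\hat{\mathrm E}D_\tau\le C\theta^{1/4}D\le D/2$ for a fixed small $\theta$.

Since $\mathrm E|\Phi(S'_\tau)-M_\tau|\le D^2$, we also have
$$|A(S)-A(S')|\le\hat{\mathrm E}|A(S_\tau)-A(S'_\tau)|+2\omega D^2+3\epsilon.$$
If $D^2>\theta$, the left side is at most $\omega D/\sqrt\theta$. Induction on $j$ gives
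$$|A(S)-A(S')|\le(C\omega+2^{-j})D(S,S')+3j\epsilon.$$
Now apply Lemma 3.5 with a smaller $\theta$. It gives $|A(S)-A(\psi)|\le\omega/4+2^{-j}+4j\epsilon$ for every $S$. Take $j\asymp\log(1/\epsilon)$. ∎

Call $\mathcal N$ an *$\mathsf n$-gauge*, where $\mathsf n\ge1$, if it is monotone, $1$-homogeneous and shift-invariant, $\mathcal N^p$ is subadditive, and
$$c\sup_s\int_s^{s+1/2}m^p\le\mathcal N(m)^p\le\mathsf n|m|^p.$$

**Theorem 3.7.** *For every $\mathsf n$-gauge there is $\mathsf c(\mathcal N)\in[c,C\mathsf n]$ such that, for all sources and all $0<\eta\le1/2$,*
$$\eta\,\mathrm E\,\mathcal N(m^S)^{p(1-\eta)}=\big(\mathsf c(\mathcal N)+O(\mathsf n^2\eta^{1/3})\big)\Phi(S)^{1-\eta}.$$

*Proof.* Let $U(S,x):=\mathrm E\min\{\mathcal N(m^S)^p,x\}$. It is subadditive in $S$, and $0\le x\partial_xU\le C\mathsf n\Phi(S)$ by Lemma 3.2. Let $\Phi(S)=1$, $x\ge1$ and $\ell\ge1$. Suppose that $\tau\le\sigma_{Bx}$ and $x\mathrm P\{\tau<\infty\}\le1$. We claim that
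$$U(S,xe^\ell)-U(S,x)=\mathrm E[U(S_\tau,xe^\ell);\tau<\infty]+O(\mathsf n^2).\tag{3.6}$$
The lower bound follows from monotonicity. For the upper bound, split $m^S$ at $\tau$. The earlier piece $m_-$ satisfies
$$\mathcal N(m_-)^p\le\min\{\mathcal N(m^S)^p,\mathsf nx\}+\mathsf n|m_-|^rx^{1-r/p}.$$
By Lemma 3.2, the right side has mean at most $U(S,x)+C\mathsf n^2$. This proves (3.6).

Set $A(S):=U(S,e^\ell\Phi(S))/(\ell\Phi(S))$. Subadditivity gives $|A(S)-A(S')|\le C\mathsf nD(S,S')$. Formula (3.6) with $x=1$ gives $A(S)=\hat{\mathrm E}A(S_\tau)+O(\mathsf n^2/\ell)$. By Lemma 3.6, $A$ is constant up to $O(\mathsf n^2\ell^{-1/2})$. Now (3.6) with $\tau=\sigma_x$ gives
$$U(S,xe^\ell)-U(S,x)=\ell\,[A(\delta_0)+O(\mathsf n^2\ell^{-1/2})]\qquad(x\ge1).$$
Integrate $x^{-\eta}$ against $dU$. This yields
$$\eta\,\mathrm E\mathcal N^{p(1-\eta)}=A(\delta_0)+O(\mathsf n^2\ell^{-1/2}+\mathsf n\eta\ell).$$
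So the limit $\mathsf c(\mathcal N)$ exists as $\eta\to0$, and it is at least $c$ by (3.2). Take $\ell=\eta^{-2/3}$. ∎

## 4. A Priori Estimates

For a system, define
$$\nu:=\frac d2\Big(1-\frac{p_*}p\Big),\qquad V:=R^{-d-\alpha}\Phi(1_{\Lambda_R})^{1/p}\le CR^{-2\nu/p_*}.$$

**Lemma 4.1.** *Let $p/2\le q<p$ and $\mathsf T\ge(kT/(p-q))^4$. Let $S$ be carried by $[0,\mathsf T]\times B(0,e^{\sqrt{\mathsf T}})$. Let $v$ be the part of $u^S$ at times $\ge2\mathsf T$, together with the paths that move farther than $R\mathsf T^2$. Then*
$$\mathrm E\sum_nN_q(\bar v_n)\le Ce^{-\mathsf T^{2/3}}\Phi(S)^{q/p}.\tag{4.1}$$
*If moreover $S$ is carried by $[0,\mathsf T]\times B(0,CR\mathsf T^3)$ and $\Lambda$ runs over a grid of side $R$, then*
$$\mathrm E\sum_{n,\Lambda}\bar u_n(\Lambda)^q\le\frac{C\,\mathsf T^{(3d+1)(1-q/r)}}{p-q}\,\Phi(S)^{q/p}.\tag{4.2}$$

*Proof.* Convexity of $\gamma_k$ gives $a-a_k(q)\ge c(p-q)/T$. Also $N_q(S)\le e^{C\sqrt{\mathsf T}}\Phi(S)^{q/p}$. So (4.1) follows from (2.2) and (2.4). Only $C\mathsf T^{3d+1}$ terms of (4.2) remain. Apply Hölder's inequality and Lemma 3.2 to them. ∎

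We call errors of the size (4.1) *negligible*.

Now let $(k',p')$ be a system with the same discount, with $k'=k+\Delta$ and $\nu'\ge0$. Let $J'$ be $J$ restricted to $R<|z|\le R'$. Then $u'=u+v$, where $v$ is the level-$k'$ solution with source $J'*u^S$. By Kahane's inequality, upper bounds for $v$ may be computed as if this source were independent of the noise. Thus (3.3) gives, for $q<p'$,
$$\mathrm E|m^v|^q\le\frac C{p'-q}\,\mathrm E\,\Phi'(J'*u^S)^{q/p'}.\tag{4.3}$$
If we use Theorem 3.7 in place of (3.3) and let $q\uparrow p'$, we get, when $p'<p$,
$$\Phi'(S)\le \mathrm E\,\Phi'(J'*u^S).\tag{4.4}$$

Let $\rho$ be a probability measure on a unit time interval, and let $\ell\ge1$. By (2.3) and concavity, $\Phi'(\rho\otimes1_{\Lambda_\ell})\asymp\Phi'(1_{\Lambda_\ell})$. Subadditivity over cubes of side $R$ therefore gives
$$\Phi'(J'*u)\le C\min\{1+\Delta,\,1/\nu'\}\ \tilde V^{p'}\sum_{n,\Lambda}\bar u_n(\Lambda)^{p'},\qquad \tilde V:=R^{-d-\alpha}\Phi'(1_{\Lambda_R})^{1/p'}.\tag{4.5}$$

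**Proposition 4.2.** *Let $0<\theta\le(p-p_*)/2$ be small, and suppose that $\gamma(p-\theta)>a(p-\theta)$. Then*
$$T\le(k/\theta)^C\qquad\text{and}\qquad k\nu\le C\log(k/\theta).$$

*Proof.* Put $p'=p-\theta$. By continuity there is $k'>k$ with $a_{k'}(p')=a$. Apply (4.4), (4.5) and (4.2) to $S=1_{\Lambda_R}$, and cancel $\Phi'(1_{\Lambda_R})$. Since $r$ is close to $p_\circ$,
$$1\le C\theta^{-2}(kT/\theta)^{1/4}V^{p'}.$$
Lemma 3.3 for the exponents $p'<p$, together with (3.4), gives $T\le C\theta^{-2}V^{-2p'}$. Hence $V\ge(\theta/k)^C$, and both claims follow. ∎

Suppose that $p_\circ>p_*$. Since $a_k(p_\circ)<\lambda$, the proposition would apply to $p=p_\circ$ with a fixed $\theta$, and would give $k\le C\log k$ for all large $k$. Therefore
$$p_\circ=p_*,$$
which is the first assertion of Theorem 1.4. Taking $\theta=(p-p_*)/2$, we also obtain
$$k+T\le\nu^{-C_1}\qquad\text{whenever $a\le\lambda$ and $\nu>0$.}\tag{4.6}$$

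For $a\ge a_k(p_*)$ near $\lambda$, let $\nu_k(a)$ be the value of $\nu$ in the system with level $k$ and discount $a$. It is continuous, decreasing in $k$ and increasing in $a$. It is also *concave* in $a$, because $x\mapsto x\gamma_k(1/x)$ is convex and decreasing. We have $\nu_k(\lambda)>0$ and $\nu_k(\lambda)\to0$. For $a>\lambda$, the limit $\nu_\infty(a)$ is positive and corresponds to the root of $\gamma(p)=ap$.

## 5. The Renormalization Flow

### 5.1. One step

Put $K:=1/\nu$ and $C_0:=2C_1+4$. Call a system *regular* if $k$ and $K$ are large and $k+T\le K^{C_0}$. Choose $\mathsf T\in[K^{20C_0},K^{40C_0}]$, and put $L:=R\mathsf T^3$ and $\mathsf n:=K^{1/100}$. Fix $r$ so close to $p_*$ that $\mathsf T^{(3d+1)(1-q/r)}\le\sqrt{\mathsf n}$ for all $q$ in a neighborhood of $p_*$.

We write $\approx$, $\lessapprox$ and $\gtrapprox$ for relations that hold up to a factor $1+O(K^{-c})$. A source is *local* if it is carried by $[0,\mathsf T]\times\Lambda_L$, up to translation.

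**Lemma 5.1.** *In a regular system, let the sources $S_i$ be carried by $[0,\mathsf T]\times B(0,e^{\sqrt{\mathsf T}})$ and lie at mutual distances at least $3R\mathsf T^2$. Then $\Phi(\sum S_i)\approx\sum\Phi(S_i)$.*

*Proof.* Let $Y_i$ be the value of $\Phi$ at time $2\mathsf T$ on the paths from $S_i$ that move at most $R\mathsf T^2$. These variables are independent, and $\mathrm EY_i\approx\Phi(S_i)$ by (2.2). Hence
$$\Phi\Big(\sum S_i\Big)\ge \mathrm E\max_iY_i\ge\sum_i\mathrm EY_i-\Big(\sum_i\mathrm EY_i^{1/2}\Big)^2 .$$
The last term is negligible by (4.1). The reverse inequality is subadditivity. ∎

For $m$ carried by an interval of length $\mathsf T$, define
$$W(m):=L^{-d-\alpha}\Phi(m\otimes1_{\Lambda_L})^{1/p},\qquad W:=L^{-d-\alpha}\Phi(1_{\Lambda_L})^{1/p}.$$
By Lemma 5.1, changing $\mathsf T$ changes these only by a factor $1+O(K^{-c})$. By concavity, subadditivity and Hölder's inequality, the following are $\mathsf n$-gauges:
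$$\Theta(m):=\sup_s\frac{W(m1_{[s,s+\mathsf T]})}{W},\qquad\mathcal N_1(m):=\sup_s\Big(\int_s^{s+2\mathsf T}m^p\Big)^{1/p}.$$
Set
$$G:=\tfrac d2c_J^{p_*}|\mathbb S^{d-1}|\,\mathsf c(\Theta)W^p,\qquad g:=GK^2,\qquad\kappa:=\mathsf c(\mathcal N_1).$$

For local $S$ and $q=p(1-\eta)$ with $K^{-2}\le\eta\le CK^{-1/5}$,
$$\eta\,\mathrm E\int_0^\infty m^S(t)^q\,dt\approx\kappa\,\Phi(S)^{1-\eta}.\tag{5.1}$$
Indeed, $\int_0^{2\mathsf T}m^q\le(2\mathsf T)^\eta\mathcal N_1^q$. Conversely, $\int m^q\ge K^{-\eta}\mathcal N_1^q$ unless $\mathcal N_1^p\le\sup m^p/K$, and Doob's inequality controls that case. So (5.1) follows from Theorem 3.7.

**Lemma 5.2.** *Let $(k,p)$ be regular. Let $(k',p')$ have the same discount, with $k'=k+hK$, $0\le h\le2$ and $\nu'\ge0$. Put $b:=1-\nu'/\nu$.*

*(a) If $h=1$, then $g\le C$.*

*(b) If $g$ is bounded, then $\tilde V^{p'}\le C\mathsf nK^{-2}$ and $b\le gh+O(K^{-c})$. Moreover, $\mathsf c'(\mathcal N)\approx\mathsf c(\mathcal N)$ for $\mathsf n$-gauges, and $\Phi'(S)^{1/p'}\approx\Phi(S)^{1/p}$ for local $S$.*

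*(c) If also $h\ge K^{-1/2}$, then $b(1+b)\ge ghe^{-2h}-O(K^{-c})$, and*
$$e^{-2h}\lessapprox(W'(m)/W(m))^{p_*}\lessapprox e^{-2h(1-b)}.$$

*Proof.* Write $q=p(1-\eta)$ and $\eta':=1-p'/p\approx2b/(dK)$. Let $u^\circ$ be the part of $u^{\delta_0}$ that stays in $[0,\mathsf T]\times B(0,R\mathsf T^2)$, and let $m^\circ$ be its mass. The rest of $u^{\delta_0}$ is negligible. Split $J'=J_{\rm near}+J_{\rm far}$ at $|z|=L\mathsf T$, and put $S^\circ:=J_{\rm far}*u^\circ$. Away from the boundary of the annulus, the density of $S^\circ$ is $\approx m^\circ(s)J(z)$.

*Step 1: a lower bound.* Let $h\ge K^{-1/2}$, and take $\eta=\eta'+2/(dK)$. Fill the annulus with cubes of side $L$, separated by $3R\mathsf T^2$. Lemma 5.1 and Theorem 3.7 give
$$\eta\,\mathrm E\Phi(S^\circ)^{1-\eta}\gtrapprox\frac{2}{dK}\,ghe^{-2h}.$$
Apart from a negligible part, the level-$k$ paths from $S^\circ$ use noise that is independent of $u^\circ$. Put $Y_0=|m^\circ|$ and $Y_1=|m^{S^\circ}|$, with that part removed. By (3.3), used conditionally, and the Cauchy–Schwarz inequality,
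$$\mathrm E(Y_0\wedge Y_1)^q\le C\,\mathrm E\big[Y_0^{q/2}\Phi(S^\circ)^{q/2p}\big]\le C(\eta\,\mathrm EY_0^q\,\mathrm EY_1^q)^{1/2}.$$
Since $|m'|\ge Y_0\vee Y_1$, we obtain
$$\mathrm E|m'|^q\gtrapprox\frac{\mathsf c(|\cdot|)}\eta\Big(1+\frac{ghe^{-2h}}{1+b}\Big).\tag{5.2}$$
The left side is at most $CK$ by (3.3). This proves (a).

*Step 2: $V^p\le C\mathsf nG$.* Take $\eta=1/K$. By (3.3),
$$\Phi(1_\Lambda)^{1-\eta}\le C\eta\sum_n\mathrm E\|u_n^{1_\Lambda}\|^q.$$
Sum this over the cubes $\Lambda$ of side $R$ in the middle half of $\Lambda_L$. Up to negligible errors, $\|u_n^{1_\Lambda}\|=u_n^{1_\Lambda}(\Lambda_L)$. By time reversal, this has the law of $u_n^{1_{\Lambda_L}}(\Lambda)$. Now (4.2) gives $(L/R)^d\Phi(1_{\Lambda_R})\le C\mathsf n\Phi(1_{\Lambda_L})$, which implies the claim.

*Step 3: comparison of the two systems.* Take $\eta=K^{-1/5}$. For local $S$, (4.3), (4.5) and (4.2) give
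$$\mathrm E|m^v|^q\le C\mathsf nK\tilde V^q\eta^{-2}\Phi(S)^{1-\eta}.\tag{5.3}$$
With $S=1_{\Lambda_R}$, this and (3.3) yield
$$\tilde V^q\le CV^q+C\mathsf nK^{6/5}V^q\tilde V^q.$$
By Step 2 the last term can be absorbed. So $\tilde V\le CV$, which is the first claim of (b).

The right side of (5.3) is now at most $K^{-1/2}\eta^{-1}\Phi(S)^{1-\eta}$. Hence $\mathrm E\mathcal N(m')^q\approx \mathrm E\mathcal N(m)^q$ for every $\mathsf n$-gauge. Apply Theorem 3.7 in both systems. The source $\delta_0$ gives $\mathsf c'\approx\mathsf c$. Local sources then give $\Phi'^{\,1/p'}\approx\Phi^{1/p}$. Monotonicity gives $\Phi'^{\,1/p'}\gtrapprox\Phi^{1/p}$ for *all* sources.

*Step 4: the bounds on $b$.* The left side of (5.2) is $\approx\mathsf c(|\cdot|)/(\eta-\eta')$. This gives the lower bound on $b$.

For the upper bound we may assume that $\eta'\ge K^{-2}$. We use (4.4) with $S=\delta_0$. By (4.5) and (4.2), $J_{\rm near}$ contributes at most $C\mathsf n^2K^{-2}(\log K)/\eta'$. Subadditivity over cubes of side $L$, and Step 3, give
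$$\Phi'(S^\circ)\lessapprox c_J^{p_*}|\mathbb S^{d-1}|\,hK\,W^{p'}\Theta(m^\circ)^{p'}.$$
Also $\mathrm E\Theta(m^\circ)^{p'}\approx\mathsf c(\Theta)/\eta'$ and $W^{p'}\lessapprox W^p+K^{-3}$. Thus $\eta'\lessapprox2gh/(dK)+K^{-3/2}$, as required.

*Step 5: the bounds on $W'$.* Tile $\Lambda_{L'}$ by cubes of side $L$. Step 3, with Lemma 5.1 for the lower bound and subadditivity for the upper bound, gives
$$e^{dhK/p}\lessapprox\frac{\Phi'(m\otimes1_{\Lambda_{L'}})^{1/p'}}{\Phi(m\otimes1_{\Lambda_L})^{1/p}}\lessapprox e^{dhK/p'}.$$
Since $d+\alpha-d/p=2\nu/p_*$, this is the last claim. ∎

### 5.2. The Riccati equation

**Proposition 5.3.** *Fix $A$, and consider a regular system with $g\le A$. Let $z$ solve $z'=1-g-z^2$ with $z(0)=1$. Assume that the systems met below are regular.*

*(a) If $x\le A$, $z(x)\ge1/A$ and $k'=k+xK$, then*
$$K\nu_{k'}=z(x)+O(K^{-c}),\qquad K^2G_{k'}=-z'(x)+O(K^{-c}),$$
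$$\kappa_{k'}\approx\kappa_k,\qquad W_{k'}(m)^{p_*}\approx W_k(m)^{p_*}\exp\Big(-2\int_k^{k'}\nu_j\,dj\Big).$$

*(b) If $g$ is small enough, then $a>\lambda$ and $\nu_\infty(a)\ge(1-Cg-o(1))\nu$.*

*Proof.* Lemma 5.2 gives
$$b=gh+O(h^2+K^{-c}),\qquad K^2G'=g(1-2h)+O(h^2+K^{-c}).$$
The primed system exists for small $h$. Otherwise, by continuity, $b$ would reach $1$, contrary to Lemma 5.2(b). These relations are Euler's scheme for $z'=-\mathsf g$, $\mathsf g'=-2z\mathsf g$, and this system conserves $z^2-\mathsf g$. Steps of size $h\asymp K^{-c/2}$ give (a). For $\kappa$, use (5.1) in both systems.

For (b), take steps with $h=1$. Each step has $b\le g+O(K^{-c})$, and replaces $g$ by at most $g/2+O(K^{-c})$. After $\log^2K$ steps, $\nu$ has lost a fraction at most $Cg+o(1)$, and $k\nu\ge\frac12\log^2K$. The conclusion of Proposition 4.2 now fails for $\theta=K^{-2}$. Hence $\gamma(p-\theta)\le a(p-\theta)$ at that level, which gives (b). ∎

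### 5.3. Proof of Theorem 1.4

First let $a=\lambda$. All large levels are regular by (4.6), and $g\le C$ by Lemma 5.2(a). We claim that $g\to1$.

- If $g\ge1+c$ at arbitrarily large levels, then $z$ reaches zero with nonzero slope. So $g$ is unbounded at later levels, which is impossible.
- If $g\le1-c$ at arbitrarily large levels, then $g$ becomes small at later levels. This contradicts Proposition 5.3(b).

Thus $g\to1$, and hence $k\nu_k(\lambda)\to1$. Since $T$ decreases in $a$, all systems used below are regular. We take $\mathsf T=k^{30C_0}$ from now on. The choice is harmless, because Proposition 5.3 identifies $-G$ with the slope of $\nu$, up to $O(k^{-2-c})$.

Fix a large $k_1$. Let $K(a)$ be the first $k\ge k_1$ at which $|k\nu_k(a)-1|=1/2$. It is finite for $a\ne\lambda$, and tends to infinity as $a\to\lambda$. For $k\le K(a)/4$, Lemma 5.2(a) gives $g\le C$. So $\nu^2-G$ changes by $O(k^{-2-c})$ on $[k,4k]$. Summing these errors, we find $I(a)=O(K(a)^{-2})$ such that
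$$\nu_k^2-G_k=I(a)+O(k^{-2-c}).$$
Therefore $1/\nu$ follows the equation $w'=1-I(a)w^2$, with an error $O(k^{1-c})$ on each $[k,4k]$. Gronwall's inequality gives
$$\nu_k(a)=\sqrt{I(a)}\,\coth\big(k\sqrt{I(a)}\big)+O(k^{-1-c})\qquad(k_1\le k\le K(a)),\tag{5.4}$$
with the usual meaning when $I\le0$. In particular $I(\lambda)=0$, $|I(a)|\asymp K(a)^{-2}$, and $I(a)$ has the sign of $a-\lambda$. For $a\downarrow\lambda$, Proposition 5.3 extends (5.4) to any fixed multiple of $K(a)$, and gives
$$\nu_\infty(a)\sim\sqrt{I(a)}.\tag{5.5}$$

Now we use concavity in $a$. If $|I(a)|\le K^{-2}$ and $k=K^{1-c/4}$, then (5.4) reads
$$3(\nu_k(a)-1/k)/k=I(a)+O(K^{-2-c'}).$$
Thus $I$ is concave up to this error. Put $\iota(\epsilon):=|I(\lambda+\epsilon)|$. For small $\epsilon>0$ and $\epsilon'\in[\epsilon/2,\epsilon]$, we get
$$\frac{\iota(-\epsilon')}{\epsilon'}\le\big(1+C\iota(-\epsilon)^c\big)\frac{\iota(-\epsilon)}\epsilon,\qquad\iota(\epsilon)\le2\iota(-\epsilon),\qquad\frac{\iota(\epsilon')}{\epsilon'}\ge\big(1-C\iota(\epsilon)^c\big)\frac{\iota(\epsilon)}\epsilon .$$
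The first inequality makes $\iota(-2^{-j})$ decay geometrically. Its errors are therefore summable, and $\iota(-\epsilon)\le C\epsilon$. By the second, $\iota(\epsilon)\le C\epsilon$. By the third, $\iota(\epsilon)/\epsilon$ has a positive finite limit. Define $\varsigma$ by
$$I(\lambda+\epsilon)\sim2p_*\epsilon/\varsigma^2\qquad(\epsilon\downarrow0).\tag{5.6}$$
Theorem 1.4 follows from (5.5) with $a=\gamma(p)/p$. ∎

We record two consequences.

First, since $\iota(-\epsilon)\le C\epsilon$, there is $c_2>0$ such that $\epsilon_k:=c_2k^{-2}$ satisfies $K(\lambda-\epsilon_k)\ge16k$. For $a\in[\lambda-\epsilon_k,\lambda]$ and levels $k_1\le j\le4k$, we then have
$$\nu_j\asymp1/j,\qquad g\le C,\qquad\kappa_j\le C.\tag{5.7}$$

Second, let $a=\lambda+\mathsf e/(p_*k^2)$ with $\mathsf e\ge0$ fixed. Let $m\ne0$ be bounded with compact support. As $k\to\infty$,
$$\kappa_k\to\kappa_*,\qquad k^2W_k(m)^{p_*}\to\mathsf w(m)\hat\varrho(\mathsf e),\qquad\hat\varrho(\mathsf e):=\Big(\frac{\sqrt{2\mathsf e}/\varsigma}{\sinh(\sqrt{2\mathsf e}/\varsigma)}\Big)^2,\tag{5.8}$$
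where $\kappa_*,\mathsf w(m)\in(0,\infty)$ do not depend on $\mathsf e$. To see this, use Proposition 5.3(a) and (5.4) between a fixed level $k_2$ and $k$. The total relative error is $O(k_2^{-c})$. At level $k_2$, let $a\downarrow\lambda$, using Theorem 3.7, (5.1) and monotone convergence. Then let $k_2\to\infty$.

The function $\hat\varrho$ is the Laplace transform of a bounded, uniformly continuous density $\varrho$. This is the density of the sum of two independent hitting times of $1/\varsigma$ by a three-dimensional Bessel process started at $0$.

## 6. A Local Limit Theorem

So far we have controlled integrals over time. We now pass to a fixed time. In this section the level is comparable to $k$ and at most $4k$, and $a\in[\lambda-\epsilon_k,\lambda]$.

Fix $\theta$ and $\psi$ as in Lemma 3.5. Call $S$ *good* if $\Phi(|S-\mu\psi_\xi|)\le\theta\Phi(S)$ for some $\mu$ and $\xi$. When $\Phi(S)=1$, let $\tau(y)$ be the time obtained by applying Lemma 3.5 at $\sigma_{e^y}$.

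**Lemma 6.1.** *There is $c_0>0$ such that the following holds when $\theta$ is small and $Y$ and $k/Y$ are large, depending on $\theta$. From every good state with $\Phi=1$, there are a randomized stopping time $\tau$ and an event $E\in\mathcal F_\tau$ such that $M\le e^Y$ on $[0,\tau]$, the state $S_\tau$ is good on $E$, and*
$$\hat{\mathrm P}\{E,\ \tau\in dt\}=c_0Y^{-2}1_{[Y^2,2Y^2]}(t)\,dt.$$

*Proof.* Let $\Phi_\epsilon$ and $p_\epsilon$ belong to the discount $a+\epsilon$, where $\epsilon\ge0$. The process $e^{-p_\epsilon\epsilon t}\Phi_\epsilon(e^{-\epsilon\,\cdot}S_t)$ is a martingale. By (3.4), it is bounded by $CM_t^{p_\epsilon/p}$. Also $\Phi_\epsilon(\psi)\ge\|\psi\|^{p_\epsilon}\ge c$.

Stop this martingale at $\tau(y)$, with $\epsilon=\mathsf e/(p_*y^2)$. Let $y$ and $k/y$ tend to infinity. By (5.4)–(5.6), uniformly over good states,
$$\hat{\mathrm E}e^{-\mathsf e\tau(y)/y^2}=e^{-2\sqrt{2\mathsf e}/(d\varsigma)}+O(\theta)+o(1).\tag{6.1}$$
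So $\tau(y)/y^2$ is close in law to a $\frac12$-stable variable, which has a positive continuous density on $(0,\infty)$.

Let $\mathcal P(Y,c)$ denote the assertion of the lemma with $c$ in place of $c_0$. Given an integer $N$, put $Y'=8NY$ and $\tau_i=\tau(4(N+i-1)Y)$ for $1\le i\le N$. By (6.1) there is $c_1$, independent of $N$, such that for all $t\in[Y'^2,2Y'^2]$,
$$\hat{\mathrm P}\{S_{\tau_i}\text{ is good},\ t-\tau_i\in[Y^2,2Y^2]\}\ge c_1(8N)^{-2}.$$
Here $\theta$ must be small, and $Y$ and $k/Y$ large, depending on $N$. Take $N=\lceil4/c_1\rceil$ and $c_0=c_1/(128N^3)$.

Suppose that $\mathcal P(Y,c)$ holds with $c\le c_0$. Make one attempt at each good $\tau_i$. Each attempt ends before $\tau_{i+1}$, and the probability of an earlier success is at most $Nc\le c_1(8N)^{-2}/2$. So the time of the first success has density at least
$$N\cdot\tfrac12c_1(8N)^{-2}\cdot cY^{-2}\ge2c\,Y'^{-2}$$
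on $[Y'^2,2Y'^2]$. After thinning, we obtain $\mathcal P(Y',2c)$.

It remains to start the induction with some $c>0$. For $Y$ in a fixed large range $[Y_0,8NY_0]$, choose $\tau$ uniformly and independently in $[Y^2,2Y^2]$. By the proof of Lemma 3.5, $S_\tau$ is good with positive probability, while $\log M$ stays below some constant. This constant may exceed $Y$. Repeat the above construction finitely many times, using only $i=1$. The probability stays positive, and the bound on $\log M$ eventually falls below the current scale. ∎

Define
$$\Psi(S,t):=\mathrm E\big[1-e^{-m^S(t)}\big],\qquad Q(S,y,t):=e^y\Psi(e^{-y/p}S,t).$$
Both are monotone and subadditive in $S$, and $Q\le\Phi(S)$. For $q=p(1-\eta)$,
$$\int_{\mathbb R}e^{-\eta y}Q(S,y,t)\,dy=\tfrac pq\,\Gamma(1-q)\,\mathrm Em^S(t)^q.\tag{6.2}$$

**Theorem 6.2.** *(a) If $\Phi(S)=1$ and $\ell\asymp k$, then for all $t$,*
$$\int_\ell^\infty e^{-y/\ell}Q(S,y,t)\,dy\le C/k.$$

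*(b) Let the level be $k$ and $a=\lambda$. Let $S_k$ be local sources in a fixed time interval, with $\Phi(S_k)=1$. Suppose that $\Phi_{\mathsf e/(p_*k^2)}(S_k)$ converges, for every $\mathsf e\ge0$, to the Laplace transform of a bounded, uniformly continuous density $\varrho_1$. Then, for $\varphi\in C_c^1(0,\infty)$ and locally uniformly in $s$,*
$$k\int\varphi(y/k)Q(S_k,y,sk^2)\,dy\to\Gamma(1-p_*)\kappa_*\int\varphi(x)(\varrho_1*\mu_x)(s)\,dx.$$
*Here $\{\mu_x\}$ is a fixed family of probability measures with $\mu_x\Rightarrow\delta_0$ as $x\to0$.*

*Proof.* Alternate Lemmas 3.5 and 6.1 at most $n_0$ times, with $Y=\delta\ell$, and stop at the first success. Call the resulting time $\tau$ and the event of success $E$. Choose $n_0$ so that $\hat{\mathrm P}(E)\ge1-\theta$. Then choose $\delta$ so small that $\log M\le2n_0\delta\ell\le\ell/2$ up to time $\tau$. On $E$, the law of $\tau$ is a mixture of uniform laws on intervals of length $Y^2$.

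Since $1-e^{-x}\le x^r$ and $m^p\le M$, the event $\{t<\tau\}$ contributes at most $e^{-c\ell}$ to $Q$ when $y\ge\ell$. Hence
$$Q(S,y,t)=\mathrm E[Q(S_\tau,y,t-\tau);\,\tau\le t]+O(e^{-c\ell}).\tag{6.3}$$

(a) Let $\Omega(\ell)$ be the supremum of $\ell^{-1}\int_\ell^\infty e^{-y/\ell}Q\,dy$ over all $t$ and all $S$ with $\Phi(S)=1$. In (6.3), replace $S_\tau$ on $E$ by a multiple of $\psi$. By (6.2), (5.1) and (5.7), this term contributes at most $CY^{-2}$.

The remainder, and the state on $E^c$, have expected $\Phi$ at most $2\theta$. We bound their contribution by scaling: $Q(x^{1/p}S,y,t)=xQ(S,y-\log x,t)$. For $k^{1/5}\le\ell\le Ck$, this gives
$$\Omega(\ell)\le C_\theta\ell^{-2}+C\sqrt\theta\,[\Omega(\ell/2)+\Omega(\ell)].$$
For small $\theta$, it follows that $\Omega(\ell)\le C\ell^{-2}+\Omega(\ell/2)/16$. Since $\Omega\le1$, iteration yields $\Omega(\ell)\le C\ell^{-2}+C(k^{1/5}/\ell)^4$. This proves (a).

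(b) Denote the left side, at time $t=sk^2$, by $\bar Q(S_k,t)$. By (a) it is bounded, uniformly over sources with $\Phi=1$. By (a) and (6.3),
$$\bar Q(S_k,t)=\hat{\mathrm E}[\bar Q(\psi,t-\tau);E]+O(\sqrt\theta+n_0\delta)+o(1).$$
The first term is Lipschitz in $t$ with constant $CY^{-2}$. So $s\mapsto\bar Q(S_k,sk^2)$ is asymptotically equicontinuous, and it suffices to identify its weak limit.

Apply (6.2), and then (5.1) in the system with discount $\lambda+\mathsf e/(qk^2)$. By (5.4) and (5.8), for $\beta>0$,
$$\frac1k\iint e^{-\beta y/k-\mathsf et/k^2}Q(S_k,y,t)\,dy\,dt\to\frac{\Gamma(1-p_*)\kappa_*\hat\varrho_1(\mathsf e)}{\beta+\chi(\mathsf e)},$$
where
$$\chi(\mathsf e):=\frac2d\Big(\frac{\sqrt{2\mathsf e}}\varsigma\coth\frac{\sqrt{2\mathsf e}}\varsigma-1\Big).$$
The function $\chi$ is a Bernstein function. Let $\mu_x$ have Laplace transform $e^{-x\chi}$. The continuity theorem for Laplace transforms finishes the proof. ∎

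## 7. Proof of Theorem 1.2

Put $s_t:=t^{-3/(2p_*)}$. Let $u^{(k)}$ be the level-$k$ solution from $\delta_0$, with discount $\lambda$. Let $u^{[t_1]}$ be the part that stays in $[0,t_1]\times B(0,t_1)$. We classify paths by their largest jump.

### 7.1. More a priori estimates

Fix $q$ slightly smaller than $p_*$. For a part $v$ of $u^{(k)}$, put
$$\mathsf N_k(v):=\sum_{n,\Lambda}\big(e^{\epsilon_kn}\bar v_n(\Lambda)\big)^q,$$
where $\Lambda$ runs over a grid of side $e^k$.

**Lemma 7.1.** *$\mathrm E\mathsf N_k(u^{(k)})$ is bounded for large $k$, and*
$$\lim_{t_1\to\infty}\limsup_{k\to\infty}\mathrm E\mathsf N_k(u^{(k)}-u^{[t_1]})=0.$$

*Proof.* Use the discount $\lambda-\epsilon_k$, and let $j\le k/2$ be large. Apply Kahane's inequality and (4.2) at level $2j$. Then apply (4.5), Lemma 5.2(b) and (4.2) at level $j$. With $\mathsf n\asymp j^{1/100}$, we obtain
$$\mathrm E\mathsf N_k(u^{(2j)}-u^{(j)})\le C\mathsf n^2(j\cdot\mathsf nj^{-2})^{q/p'}\le Cj^{-1/2}.$$
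Sum over $j=k/2,k/4,\dots$, down to a large fixed level. At that level, use (2.4) and dominated convergence. ∎

**Lemma 7.2.** *Let $k\ge t^{1/4}$. Consider the paths that follow $v$, make a jump of size in $(e^k,e^{2k}]$, and then make no jump larger than $e^{2k}$. Their mass $Y$ at time $t$ satisfies*
$$\mathrm E[1-e^{-Y/s_t}]\le C\big(t^{3/2}k^{-3}e^{-ct/k^2}\big)^{1/2}\,\mathrm E\mathsf N_k(v).$$

*Proof.* By Kahane's inequality we may use an independent noise after the jump. We work at level $2k$, with discount $\lambda-\epsilon_k$. After translation, the cell $(n,\Lambda)$ produces a source bounded by
$$\omega\,(e^k+|z|)^{-d-\alpha}\rho(ds)\,dz\quad\text{on }|z|\le2e^{2k},\qquad\omega:=Cs_t^{-1}e^{-\epsilon_k(t-n)}\bar v_n(\Lambda),$$
where $\rho$ is a probability measure on a unit interval.

Cut this source into cubes of side $L$, where $L$ belongs to level $k/2$. By (5.7) and Lemma 5.2(b), applied a bounded number of times, $\Phi(\rho\otimes1_{\Lambda_L})\le Ck^{-2}L^{p(d+\alpha)}$. Write $e^{-y}$ for the value of $\Phi$ on the piece at $z$. If $\omega\le e^{k/10}$, then $y\ge k/4$.

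Change variables from $|z|$ to $y$, and put $\tilde p=p(1-4/k)$. By Theorem 6.2(a), the sum of $\Psi$ over the cubes is at most
$$C\omega^{\tilde p}k^{-2}\int_{k/4}^\infty e^{-4y/k}Q\,dy\le C\omega^{\tilde p}k^{-3}.$$
If $\omega>e^{k/10}$, this bound exceeds one anyway. Sum over the cells, and use $\min(1,x)\le x^{q/\tilde p}$. ∎

Let $k=t^{1/4}$. The paths with no jump larger than $e^k$ have a $p_*$-th moment at most $e^{-p_*\epsilon_kt}=e^{-c\sqrt t}$, so they can be ignored. Summing Lemma 7.2 over dyadic levels gives two facts. The variables $\|\mathcal M_t\|$ are tight. And the paths whose largest jump has logarithm outside $[\sqrt t/A,A\sqrt t]$ contribute a mass that tends to zero in probability, as $t\to\infty$ and then $A\to\infty$.

### 7.2. The main contribution

Divide $[\sqrt t/A,A\sqrt t]$ into bands $(k,(1+h)k]$. Split each path at its first jump in the band of its largest jump. By Lemmas 7.1 and 7.2, we may assume that the path follows $u^{[t_1]}$ before this jump. The error vanishes as $t_1\to\infty$. Let $m$ be the mass function of $u^{[t_1]}$.

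Fix a band, with $k=x\sqrt t$, and put $j=(1-h)k$. Cut the annulus in which the jump lands into cubes of side $L$, where $L$ belongs to level $j$. Up to a factor $1+o(1)$, the cube at $z$ receives the source $J(z)\,m\otimes1_{\Lambda_L}$. For $\vartheta>0$, consider
$$\Upsilon:=\sum_{\text{cubes}}\Psi\big(\vartheta s_t^{-1}J(z)\,m\otimes1_{\Lambda_L},\,t\big),$$
computed at either of the levels $j$ and $(1+h)k$.

Let $S$ be the multiple of $m\otimes1_{\Lambda_L}$ with $\Phi(S)=1$. The term at $z$ equals $e^{-y}Q(S,y,t)$. By Lemma 5.2(b) and (5.8),
$$e^{-y}\sim(\vartheta c_J)^{p_*}t^{3/2}\,\mathsf w(m)\,j^{-2}\,(L/|z|)^{p(d+\alpha)}.$$
So $y/k$ ranges, asymptotically, over $[dh,2dh]$. In particular, the individual terms tend to zero uniformly.

By the same two results, $S$ satisfies the hypothesis of Theorem 6.2(b), where $\varrho_1$ is $\varrho$ dilated by a factor $1+O(h)$. Replace the sum by an integral, and pass to the variable $y$. We find
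$$\Upsilon=C_*\vartheta^{p_*}\mathsf w(m)\,h\,\big[x^{-3}\varrho(x^{-2})+o(1)\big],\qquad C_*:=\Gamma(1-p_*)\kappa_*c_J^{p_*}|\mathbb S^{d-1}|,\tag{7.1}$$
where $o(1)$ vanishes as $t\to\infty$ and then $h\to0$.

As $t_1\to\infty$, $\mathsf w(m)$ increases to a positive limit $\mathsf w_\infty$. It is finite by Lemma 7.1, because $\mathsf w(m)\le C\sum_n(\int_n^{n+1}m)^{p_*}$. For bounded continuous $\varphi\ge0$, set
$$\mathfrak L(\varphi):=\mathrm E\exp\Big(-C_*\mathsf w_\infty\int_0^\infty\varphi(x/\varsigma)^{p_*}x^{-4}\varrho(x^{-2})\,dx\Big).$$

*Lower bound.* Separate the cubes by corridors of width $3e^j\mathsf T^2$. Keep only the paths which, after landing, make no jump larger than $e^j$ and move at most $e^j\mathsf T^2$. This does not affect (7.1), and it defines a measure $\mathcal M_t'\le\mathcal M_t$.

Given $u^{[t_1]}$, the contributions of the cubes are independent. The paths of one band end at $\log|X_t|=(x+O(h))\sqrt t$. So the conditional Laplace functional is a product of factors $1-\Psi$, and (7.1) gives
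$$\mathrm Ee^{-\mathcal M_t'(\varphi)}\to\mathfrak L(\varphi).$$
Here, and in the upper bound, we let $t\to\infty$, $t_1\to\infty$, $h\to0$ and $A\to\infty$, in this order.

*Upper bound.* Keep all the paths, and use level $(1+h)k$ after the jump. Give each landing cube its own independent noise. By Kahane's inequality, this can only decrease the Laplace transform of the total mass. That transform is again a product of factors $1-\Psi$, so (7.1) gives
$$\liminf_{t\to\infty}\mathrm Ee^{-\|\mathcal M_t\|}\ge\mathfrak L(1).$$

Since $\mathcal M_t'\le\mathcal M_t$ and the masses are tight, the two bounds force $\|\mathcal M_t-\mathcal M_t'\|\to0$ in probability. Therefore $\mathrm Ee^{-\mathcal M_t(\varphi)}\to\mathfrak L(\varphi)$ for every $\varphi$.

It remains to identify the limit. We use Williams's description of Itô's excursion measure [RY, Chapter XII, §4]. The height $x$ of a Brownian excursion has intensity proportional to $x^{-2}dx$. Given the height, the duration is the sum of two independent hitting times of $x$ by a three-dimensional Bessel process.

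Conditioning on duration one shows that $\varsigma\mathfrak m_1$ has density $x^{-4}\varrho(x^{-2})/c_\varrho$, where $c_\varrho$ is the normalizing constant. Define $\Xi$ by $\Gamma(1-p_*)\Xi^{p_*}=C_*c_\varrho\mathsf w_\infty$. Then
$$\mathfrak L(\varphi)=\mathrm E\exp\big(-\Gamma(1-p_*)\,\Xi^{p_*}\,\mathrm E\varphi(\mathfrak m_1)^{p_*}\big).$$
This is the Laplace functional of $\Xi\sum_i\Gamma_i^{-1/p_*}\delta_{\mathfrak m_i}$. ∎
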